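# Rigidity of maps from modular and Shimura curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a holomorphic map from a modular curve, or a Shimura curve over ℚ, to a curve of genus at least Cp is a quotient by a Fuchsian group. Here p is any prime not dividing the level or the discriminant, and C is absolute. We also prove that, above an absolute genus, every isomorphism between modular or Shimura curves over ℚ is induced by a Möbius transformation. This settles a conjecture of Dose, Lido and Mercuri, and the Kontogeorgis–Rotger conjecture over ℚ. Finally, we prove the conjecture of Derickx and Orlić on maps from X₀(N) for N prime.

## 1. Introduction

For a lattice Γ ⊂ PSL₂(ℝ), let X_Γ be the compactification of Γ\ℍ. Let B ⊂ M₂(ℝ) be an indefinite quaternion algebra over ℚ of discriminant D, where D = 1 means B ≅ M₂(ℚ). For a maximal order O, let Γ_O(N) be the image in PSL₂(ℝ) of the norm-one elements of O that are congruent to 1 modulo N.

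A *congruence group* is a lattice Γ containing some Γ_O(N). A prime p is *good* for Γ if we can choose N with p ∤ DN. A nonconstant holomorphic map π: X_Γ → Y to a compact Riemann surface is *modular* if it is the projection X_Γ → X_Δ, for some lattice Δ ⊃ Γ, followed by an isomorphism X_Δ ≅ Y.

### Previous results

An automorphism of X_Γ is *exceptional* if it does not come from the normalizer of Γ. Kontogeorgis and Rotger [KR, Conjecture 1.1] conjectured that only finitely many congruence groups have exceptional automorphisms. Their conjecture allows quaternion algebras over all totally real fields. It was known for particular families, including:

- X₀(N), by Ogg [Og] and Kenku–Momose [KM], completed by Elkies and Harrison;
- X₀*(N) for squarefree N [BH, BG];
- Cartan modular curves [DLM1].

Recently Dose, Lido and Mercuri [DLM2] treated all geometrically connected modular curves X_H of prime level greater than 311. They conjectured that no geometrically connected X_H of sufficiently large genus has an exceptional automorphism.

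The question was also open for the Shimura curves X₀^D(N) with N squarefree; [KR, MPSS] give criteria and computations. Isomorphisms between different Atkin–Lehner quotients of squarefree level are studied in [APS].

Less was known about maps of higher degree. Baker, González-Jiménez, González and Poonen [BGGP] proved that there are finitely many new curves of each genus g ≥ 2 dominated by some X₁(N). Derickx and Orlić [DO] showed that, for primes N < 3000, the only map over ℚ of degree greater than 1 from X₀(N) to a curve of genus at least 2 is X₀(N) → X₀⁺(N). They conjectured this for all primes.

### New results

**Theorem A.** There is an absolute constant C with the following property. If Γ is a congruence group and p is good for Γ, then every nonconstant holomorphic map from X_Γ to a curve of genus at least Cp is modular.

For example, a complex curve of genus at least 2C that is dominated by some X(N) with N odd is itself X_Δ for a congruence group Δ. For arbitrary N ≥ 2, the threshold is O(log N).

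**Theorem B.** There is an absolute constant g₀ with the following property. If Γ₁, Γ₂ are congruence groups and X_{Γ₁} has genus at least g₀, then every isomorphism X_{Γ₁} → X_{Γ₂} is induced by some γ ∈ PSL₂(ℝ) with γΓ₁γ⁻¹ = Γ₂.

The two groups are not assumed to come from the same quaternion algebra. Taking Γ₁ = Γ₂ proves the conjecture of [DLM2]. Congruence groups of bounded genus form finitely many conjugacy classes, by Lemma 2(b) below and Borel's finiteness theorem [Bo]. So Theorem B also proves the conjecture of [KR] for all quaternion algebras over ℚ. In particular, Aut X₀^D(N) is the Atkin–Lehner group for all but finitely many pairs (D,N) with N squarefree.

**Theorem C.** Let N be prime. Up to an isomorphism of the target, every nonconstant holomorphic map from X₀(N) to a curve of genus at least 2 is the identity or the quotient map X₀(N) → X₀⁺(N).

We do not treat totally real fields other than ℚ, and we do not compute C or g₀.

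### Method

The starting point is the key idea of [BGGP]. A quotient curve of genus at least 2 is determined by its differentials, so the arithmetic of those differentials at small primes constrains its geometry. There this idea gives finiteness. Here we use it to make a Hecke correspondence descend to the quotient, and we deduce that the hyperbolic metric descends too.

Comparing Hecke divisors by means of gonality goes back to [KM]; see also [DLM1]. The use of the invariant measure follows an idea of Clozel and Ullmo [CU]. The twisted Frobenius, and the bound for its fixed points, are due to Ihara [Ih].

The main obstacle is complex multiplication, because the differentials of Y need not be Hecke-stable. Sections 5 and 6 overcome this.

## 2. Standard facts

We write g(Y) for the genus and gon(Y) for the gonality over ℂ. Implied constants are absolute, except for dependence on ε. By de Franchis' theorem, maps from a curve over ℚ̄ to curves of genus at least 2 can be defined over ℚ̄, as can isomorphisms between the targets.

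**Lemma 1** (cf. [BGGP, §2.2]). Let W ⊂ H⁰(Y,Ω) have dimension at least 2. Let K(W) be the field generated over the constants by the functions ω/ω′ and d(ω/ω′)/ω″, for nonzero ω, ω′, ω″ ∈ W. The curve Y_W with this function field has genus at least dim W. If W = H⁰(Y,Ω), then Y_W = Y.

*Proof.* Choose a nonconstant x = ω/ω′. Each ω″ = dx/(dx/ω″) is a differential on Y_W, and it is regular because its pullback is regular. The last assertion follows from the canonical embedding if Y is not hyperelliptic. For y² = P(x), use x and y = dx/(dx/y). ∎

**Lemma 2.** Let Δ be a congruence group.

(a) If X_Δ dominates Y, then gon(Y) ≥ (g(Y) − 1)/10.

(b) We have area(Δ\ℍ) ≪ gon(X_Δ) ≤ g(X_Δ) + 1.

*Proof.* Choose Γ_O(N) ⊂ Δ with N ≥ 12, and let X be its curve. Abramovich [Ab] proved gon(X) ≥ (21/200)(g(X) − 1). A map X → Y of degree d gives gon(X) ≤ d·gon(Y) and g(X) − 1 ≥ d(g(Y) − 1). This proves (a), as in [BGGP, §4.3].

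The genus formula gives g(X) − 1 ≫ area(Γ_O(N)\ℍ). Dividing by the degree of X → X_Δ proves (b). ∎

For N ≥ 3, let M/ℚ be the compactified moduli curve of elliptic curves (D = 1), or of abelian surfaces with O-action (D > 1), with full level N structure. Its geometric components are copies of X_{Γ_O(N)}. Let ⟨p⟩ multiply the level structure by p. Write V(·) for the rational ℓ-adic Tate module of the Jacobian, with ℓ different from the prime p in use. The Jacobian of a disconnected curve is the product over its components.

We use the following classical results [Sh1, Sh2, Mo, Oh], which rely on the Jacquet–Langlands correspondence when D > 1. Let p ∤ DN.

**(M1)** The Hecke correspondence T_p carries each component X to a single component X′. There it is given by a double coset Γ_O(N)αΓ_O(N), with α ∈ O of reduced norm p. It is an integral curve in X × X′ of degree p + 1 over each factor.

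**(M2)** The curve M has good reduction at p, and T_p = Fr_* + ⟨p⟩_*Fr^* on the reduction.

**(M3)** V(M) ⊗ ℚ̄_ℓ is a direct sum of two-dimensional Galois representations ρ attached to weight-two newforms of level dividing a power of DN. On each summand, T_p and p⟨p⟩ act as the trace and the determinant of ρ(Frob_p).

By Ribet [R2], each ρ has exactly one of the following *types*.

- **Type 0.** The representation ρ is irreducible on every open subgroup.
- **Type E**, for an imaginary quadratic field E unramified outside DN. The representation ρ is induced from a character ψ of Gal(ℚ̄/E), and ψ/ψᶜ has infinite order, where ψᶜ is the conjugate character. This happens exactly when tr ρ(Frob_p) = 0 for all p ∤ DNℓ inert in E.

## 3. Maps along which a Hecke correspondence descends

Let X be either X₁ or X₁ ⊔ X₂, where X_i = X_{Γ_i} and each Γ_i is Γ_{O_i}(N_i) or Γ₀(N_i). Let π: X → Y be a map to a connected curve that is nonconstant on each component. Let f be its lift to the disjoint union of the corresponding upper half-planes.

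A *local symmetry* is a biholomorphism h between connected open subsets of these half-planes such that f∘h = f. Call π *rigid* if every local symmetry is the restriction of an element of PSL₂(ℝ). This property depends only on f.

A closed subgroup of PSL₂(ℝ) containing a lattice is discrete or is the whole group, because its Lie algebra is normalized by a Zariski-dense subgroup. We record two consequences.

First, **if X is connected and π is rigid, then π is modular.** Indeed, Δ = {γ : f∘γ = f} is closed and proper, so it is a lattice. Two noncritical points with the same image under f are related by a local symmetry, hence by an element of Δ. So X_Δ → Y has degree one.

Second, **if α ∈ O has norm p ∤ DN, then Γ_O(N) and α⁻¹Γ_O(N)α generate a dense subgroup.** Otherwise Γ_O(N) would have finite index in this subgroup, which would therefore be p-adically bounded. But by strong approximation its p-adic closure contains the images of two distinct maximal compact subgroups of SL₂(ℚ_p).

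Fix a prime p dividing no D_iN_i, and elements α_i ∈ O_i of norm p. Let T be the correspondence Γ_iα_iΓ_i on each component. Let Tᵗ be its transpose, and put S = TᵗT.

**Proposition 3.** If the divisor π_*S(x) depends only on π(x), then π is rigid.

*Proof.* Let μ be the hyperbolic area form. Let 𝒲 ⊂ L²(X,μ) consist of the functions φ such that h^*(φμ) = φμ almost everywhere, for every local symmetry h. This subspace is closed. It contains φ₀ = π^*ν/μ, where ν is a smooth positive area form on Y. The function φ₀ is bounded and almost everywhere positive.

We claim that S preserves 𝒲. Put s = (p+1)². On the i-th half-plane write S(z) = Σ_{k=1}^s γ_{ik}z, with γ_{ik} ∈ PSL₂(ℝ). Let h be a local symmetry from the i-th half-plane to the j-th. By hypothesis, the multisets {f(γ_{jk}hz)} and {f(γ_{ik}z)} agree for every z in the domain of h. By the identity theorem we can reindex so that

f∘γ_{jk}∘h = f∘γ_{ik} for all k.

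Thus each γ_{jk}hγ_{ik}⁻¹ is a local symmetry. For φ ∈ 𝒲 it follows that

h^* Σ_k γ_{jk}^*(φμ) = Σ_k γ_{ik}^*(φμ),

which proves the claim.

On L² we have S = A^*A, where (Aφ)(x′) = Σ_{x∈Tᵗx′} φ(x). Cauchy–Schwarz gives ‖Aφ‖ ≤ (p+1)‖φ‖. Equality forces the p + 1 terms to agree almost everywhere, so φ is invariant under α_i⁻¹Γ_iα_i as well as under Γ_i. By density, φ is then constant on each component.

Hence S/s is a positive contraction whose fixed vectors are the locally constant functions. By the spectral theorem, (S/s)ⁿφ₀ converges to the function equal on X_i to the mean value c_i > 0 of φ₀. This limit lies in 𝒲.

A local symmetry therefore satisfies h^*(c_jμ) = c_iμ. Since h is holomorphic, the same identity holds for the hyperbolic metrics, and comparing curvatures gives c_i = c_j. So h is an orientation-preserving local isometry, hence a Möbius transformation. ∎

## 4. Frobenius-stable quotients

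In Sections 4–6 we take Γ_i = Γ_{O_i}(N_i) with N_i ≥ 3. We regard X_i as a component of its moduli curve M_i, put M = ⊔M_i, and work over ℚ̄.

Let p divide no D_iN_i, and let σ ∈ Gal(ℚ̄/ℚ) be a Frobenius element at a place above p. On M(ℚ̄) put

**τ = ⟨p⟩⁻¹σ².**

By (M1) and (M2), T = T_p carries X to X′ = σX = ⟨p⟩σ⁻¹X, componentwise. So τ preserves each component of X. It acts semilinearly on functions and differentials, and linearly on V(X). By (M2),

T = σ(1 + pτ⁻¹): V(X) → V(X′),  Tᵗ = (τ + p)σ⁻¹: V(X′) → V(X).  (1)

**Proposition 4.** If π^*ℚ̄(Y) is τ-stable and gon(Y) > 2p + 2, then π is rigid.

*Proof.* By stability, τ induces a semilinear automorphism θ of Y with πτ = θπ. Let π′ = σπσ⁻¹: X′ → Y′ be the conjugate of π, so that gon(Y′) = gon(Y). By (1),

π′_*T = σ(1 + pθ⁻¹)π_*,  π_*Tᵗ = (θ + p)σ⁻¹π′_*.  (2)

In particular, the homomorphism π′_*T: Jac X → Jac Y′ kills the identity component of ker π_*.

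Let Z be the normalization of an irreducible component of X ×_Y X. Its two projections a, b: Z → X are finite. Fix z₀ ∈ Z. The classes of

a(z) − a(z₀) − b(z) + b(z₀)

form a connected family in ker π_* that contains zero. So the divisors P(z) = π′_*T(a(z) − b(z)) are all linearly equivalent.

Now P(z) − P(z₀) is principal and is a difference of two effective divisors of degree 2p + 2. The gonality hypothesis forces P(z) = P(z₀). For general z, the support of P(z) avoids any prescribed finite set. Hence P(z) = 0 for all z.

Thus π′_*T(x) depends only on π(x). The second identity in (2) shows in the same way that π_*Tᵗ(x′) depends only on π′(x′). So π_*TᵗT(x) depends only on π(x), and Proposition 3 applies. ∎

## 5. Complex multiplication and Theorem B

By (M3), the ℚ-algebra generated by the Hecke operators T_p on Jac M_i is a product of number fields. The type of an eigensystem is determined by which eigenvalues vanish, so it is constant on each factor. For each type κ there is therefore an idempotent ε_κ ∈ End(Jac M) ⊗ ℚ projecting onto the summands of type κ.

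**Lemma 5.** Let a be an endomorphism of Jac M over ℚ̄. Then a commutes with every ε_κ. Moreover, aε_κ commutes with τ if κ = 0, or if κ = E and p is inert in E.

For modular curves and κ = 0, this is also proved in [DLM2, §2].

*Proof.* The action of a on V(M) commutes with an open normal subgroup G of Gal(ℚ̄/ℚ), which we may shrink.

There are no nonzero G-maps between summands of different types. For types 0 and E, this follows from irreducibility. For types E ≠ E′, a nonzero map would make two inducing characters ψ and ψ′ agree on G. Conjugating by an element that is trivial on E but not on E′ would give ψ′ = ψ′ᶜ on G, which is false. This proves the first assertion.

By (M3), τ acts on a summand ρ as pρ(σ)²/det ρ(σ). If ρ has type E and p is inert in E, then tr ρ(σ) = 0. So τ is the scalar −p on all summands of this type.

Finally, let u: ρ → ρ′ be a nonzero G-map between summands of type 0. It is an isomorphism and spans Hom_G(ρ,ρ′). Since G is normal, ρ′(σ) = c·uρ(σ)u⁻¹ for some scalar c. The expression g²/det g is unchanged by scaling g, so u commutes with τ. ∎

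Let R_i be the product of the primes dividing D_iN_i. If X is connected, put R₂ = R₁.

**Proposition 6.** For every ε > 0 there is a constant c_ε such that π: X → Y is rigid whenever g(Y) ≥ c_ε R₁^{1/2}(R₁R₂)^ε.

*Proof.* Put a = π^*π_* ∈ End(Jac X), extended by zero to Jac M. Its image on differentials is W = π^*H⁰(Y,Ω). By Lemma 5, W = ⊕W_κ, where W_κ is the image of aε_κ on differentials.

A nonzero element of W is nonzero on X₁. So only types occurring in M₁ contribute, and there are at most 1 + 2^{ω(R₁)} of them. Here ω counts prime factors. Choose κ with

dim W_κ ≥ g(Y)/(1 + 2^{ω(R₁)}).

Let Q be the product of the primes dividing R₁R₂. We claim that for each δ > 0 there is a prime p ∤ Q, inert in κ if κ ≠ 0, with

p ≪_δ R₁^{1/2}Q^δ.  (3)

For κ = 0, take the least prime not dividing Q. Otherwise let χ be the quadratic character of κ, whose conductor q is at most 4R₁. By inclusion–exclusion and the Pólya–Vinogradov inequality,

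Σ_{n≤x, (n,Q)=1} χ(n) ≪ 2^{ω(Q)} q^{1/2} log q.

If all primes up to x not dividing Q were split, this sum would be at least xφ(Q)/Q − 2^{ω(Q)}. Comparing the two bounds proves (3).

Define τ using this p. By Lemma 5, W_κ is τ-stable, so the field K(W_κ) is τ-stable. By Lemmas 1 and 2, its curve Y_κ has gonality at least (dim W_κ − 1)/10. Taking δ = ε/2, we see that this exceeds 2p + 2 when c_ε is large.

Proposition 4 shows that the composite X → Y → Y_κ is rigid. Every local symmetry for π is also one for this composite, so π is rigid. ∎

To apply this, we bound the bad primes of an arbitrary congruence group.

**Lemma 7.** Every congruence group Δ contains a group Γ_O(N), with N ≥ 3, such that the product R of the primes dividing DN satisfies R ≪_ε area(Δ\ℍ)^{1+ε}.

*Proof.* The group Δ lies in the commensurator B^{×,+}/ℚ^×. Let Δ¹ be its preimage in the norm-one group B¹. Let U be the closure of Δ¹ in the finite adelic points of B¹. By strong approximation and the congruence hypothesis, U is compact and open, and Δ¹ = B¹ ∩ U. Choose a maximal order O with U ⊂ ∏O_r¹.

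Let Σ consist of the primes dividing 30D and the primes r with O_r¹ ⊄ U. Then Δ ⊃ Γ_O(N) for some N ≥ 3 whose prime factors lie in Σ.

Let r ∈ Σ with r ∤ 30D. We claim that U does not surject onto SL₂(𝔽_r). Recall that, for r ≥ 5, a closed subgroup of SL₂(ℤ_r) surjecting onto PSL₂(𝔽_r) is the whole group [Se, IV.3.4].

If U did surject, its projection at r would be SL₂(ℤ_r). The quotient SL₂(ℤ_r)/(U ∩ SL₂(ℤ_r)) would then be a subquotient of ∏_{r′≠r}O_{r′}¹. By Dickson's classification, the only possible nonabelian simple subquotients of this product are A₅ and the groups PSL₂(𝔽_{r′}). So U ∩ SL₂(ℤ_r) would surject onto PSL₂(𝔽_r), and would equal SL₂(ℤ_r). This contradicts r ∈ Σ.

A proper subgroup of SL₂(𝔽_r) has index at least r, since SL₂(𝔽_r) is generated by elements of order r. The area of O¹\ℍ is an absolute constant times ∏_{r|D}(r − 1). Hence

area(Δ¹\ℍ) ≫ ∏_{r∈Σ}(r − 1).

The reduced norm maps Δ to ℚ_{>0} modulo squares, and its kernel is the image of Δ¹. For r ∉ Σ, each element of Δ normalizes SL₂(ℤ_r), so its norm has even valuation at r. The kernel therefore has index at most 2^{|Σ|}. Thus

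area(Δ\ℍ) ≫ ∏_{r∈Σ}((r − 1)/2) ≫_ε R^{1−ε}. ∎

**Proof of Theorem B.** Let u: X_{Γ₁} → X_{Γ₂} = Y be an isomorphism of curves of genus g. By Lemmas 2 and 7, there are subgroups Γ_{O_i}(N_i) ⊂ Γ_i with R_i ≪_ε g^{1+ε}. Map the disjoint union of their curves to Y, using u on the first component. For small fixed ε and large g, Proposition 6 shows that this map is rigid.

Let f₁, f₂: ℍ → Y be the two lifts. Near a general point, a branch of f₂⁻¹∘f₁ is a local symmetry. Hence f₂∘γ = f₁ for some γ ∈ PSL₂(ℝ). The group of Möbius transformations preserving f_i is Γ_i. So γΓ₁γ⁻¹ = Γ₂, and γ induces u. ∎

## 6. The Frobenius closure and Theorem A

Let X be connected, let p ∤ DN, and put L = ℚ̄(X). All subfields considered contain ℚ̄ and have finite index in L. We show that a subfield of large genus is close to being τ-stable, whatever its Jacobian.

**Proposition 8.** A subfield K ⊂ L of genus at least 100p is contained in a τ-stable subfield K⁺ ⊂ L with [K⁺:K] ≤ (72!)³.

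*Proof.* Traces of endomorphisms are taken on Tate modules, and † denotes the Rosati adjoint.

We use one inequality twice. Let Z be an integral curve in a product of two curves of genus g ≥ 1, of degree m over each factor. If z is the induced homomorphism of Jacobians, then Z² = 2m² − Tr(z†z). Adjunction and Riemann–Hurwitz give Z² + 2m(2g − 2) ≥ m(2g − 2). Hence

Tr(z†z) ≤ 2m² + 2m(g − 1).  (4)

*Step 1: Frobenius has many fixed points.* On the reduction of X over 𝔽̄_p, τ induces the purely inseparable morphism F = ⟨p⟩⁻¹Fr² of degree p². Thus τ acts on V(X) as an endomorphism of the reduced Jacobian, with τ† = p²τ⁻¹.

By (1), Tr(TᵗT) = 2 Tr τ + 4p·g(X). Applying (4) to T, and then the Lefschetz formula, gives Ihara's bound

#Fix(F) = 1 + p² − Tr τ ≥ (p − 1)(g(X) − 1).  (5)

*Step 2: a trace bound for every quotient.* Let π: X → Y have degree d and correspond to a subfield K of genus g ≥ 100p. Define

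e_K = π^*π_*/d,  t(K) = −Tr(e_Kτ).

Then e_K is a self-adjoint idempotent of trace 2g, and e_{τK} = τe_Kτ⁻¹.

A curve of positive genus dominated by a curve with good reduction has good reduction, and the map extends to a finite map of smooth models [LL, Corollary 4.10]. So we may reduce π. The reduced maps π and π∘F are distinct, because their degrees differ, and they agree on Fix(F). Counted with multiplicity, they agree at d(1 + p² + t(K)) points. By (5) and g(X) − 1 ≥ d(g − 1),

t(K) ≥ (p − 1)(g − 1) − 1 − p².

The form ‖a‖² = Tr(aa†) is positive definite on the endomorphism algebra of the reduced Jacobian. We have ‖e_K‖² = 2g and ‖τe_K‖² = 2gp². Using Cauchy–Schwarz for the upper bound, we obtain

pg/3 ≤ t(K) ≤ 2pg.  (6)

*Step 3: the degree m = [K·τK : K] is at most 72.* Write e = e_K and e′ = e_{τK}. Since τe = e′τ,

Tr(eτ) = Tr(ee′τ) = Tr(ee′·τe).  (7)

Cauchy–Schwarz gives t(K)² ≤ 2gp² Tr(ee′). By (6), Tr(ee′) ≥ g/18.

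Let π₁: X → Y₁ correspond to τK. The image of (π,π₁) has degree m over both factors and induces (m/d)π_{1*}π^*. Thus (4) gives

Tr(ee′) ≤ 2 + 2(g − 1)/m.

Since g ≥ 200, the two bounds imply m ≤ 72.

*Step 4: iteration.* Put K₀ = K and K_{n+1} = K_n·τK_n, and let m_n = [K_{n+1}:K_n]. Both K_{n+1} and τK_{n+1} are extensions of τK_n of degree m_n. Hence m_{n+1} ≤ m_n, with equality exactly when these two extensions are linearly disjoint.

The idempotent of a subfield acts on differentials as the normalized trace to that subfield. In the linearly disjoint case, compatibility of trace with base change gives

e_{K_{n+1}} e_{τK_{n+1}} = e_{τK_n} = τe_{K_n}τ⁻¹.

By (7), the equality m_{n+1} = m_n therefore implies t(K_{n+1}) = t(K_n).

Suppose m_n = m_{n+1} = m_{n+2} = m_{n+3} ≥ 2, and let g_n be the genus of K_n. Then t(K_{n+3}) = t(K_n), while g_{n+3} ≥ 8g_n − 7 > 6g_n. This contradicts (6).

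So the nonincreasing sequence m_n takes each of the values 2, …, 72 at most three times. When it first reaches 1, the field K_n is τ-stable and has degree at most (72!)³ over K. ∎

**Proof of Theorem A.** Choose Γ_O(N) ⊂ Γ with N ≥ 3 and p ∤ DN, and let X be its curve. Let f: ℍ → Y be the lift of the given map. Assume g = g(Y) ≥ 100p.

Proposition 8 gives a factorization X → Y⁺ → Y in which the function field of Y⁺ is τ-stable and deg(Y⁺ → Y) ≤ (72!)³. By Lemma 2(a), gon(Y⁺) > 2p + 2. Proposition 4 shows that X → Y⁺ is modular, so Y⁺ = X_Δ for a congruence group Δ. By Lemma 2(b),

area(Δ\ℍ) ≪ gon(Y⁺) ≤ (72!)³(g + 1).

Lemma 7 now gives a subgroup Γ_{O′}(N′) ⊂ Δ with R ≪_ε g^{1+ε}. The map f is invariant under this subgroup. Once g exceeds an absolute constant, Proposition 6 applies to the induced map, so every local symmetry of f is Möbius. Thus Y is the curve of the lattice {γ : f∘γ = f}, and this lattice contains Γ. ∎

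## 7. Prime level: proof of Theorem C

Let N be prime, let X = X₀(N), and let π: X → Y be nonconstant with g = g(Y) ≥ 2. Ribet [R1] proved that End(J₀(N)_ℂ) ⊗ ℚ is the rational Hecke algebra. Thus π^*π_* commutes with T₂, and π^*H⁰(Y,Ω) is a ℚ-rational subspace spanned by newforms. By Lemma 1, Y and π can be defined over ℚ.

**Genus 2.** Here Y is a new modular curve of level N with trivial character. Such curves of genus 2 are completely classified in [BGGP, §6.5], building on work of González-Jiménez and González. Their only levels above 3000 are 3159, 4160, 7280, 7424 and 7664, none of which is prime. For N < 3000, the theorem is the result of [DO] stated in §1.

Now let g ≥ 3. We use induction on deg π.

**The kernel of π_* on Jacobians is connected.** Otherwise H₁(X,ℤ) → H₁(Y,ℤ) is not surjective, so π factors through a nontrivial abelian étale cover Y₁ → Y. Then g(Y₁) ≥ 5, and by induction Y₁ is X₀(N) or X₀⁺(N).

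In this range of genus, Aut X₀(N) = {1, w_N} by [Og], and Aut X₀⁺(N) is trivial by [BH]. Since w_N fixes i/√N, neither curve has a fixed-point-free automorphism. This is a contradiction.

It follows that T₂ induces an endomorphism t of Jac Y = J₀(N)/ker π_*. The class of the divisor D(x) = π_*T₂(x) is therefore c(π(x)) for a morphism c: Y → Pic³Y.

**For general x we have h⁰(D(x)) = 1.** Suppose instead that h⁰(D(x)) ≥ 2 for all x. On ℍ write D = y₁ + y₂ + y₃, where

y₁(z) = f(2z),  y₂(z) = f(z/2),  y₃(z) = f((z+1)/2).

The group Γ₀(N) permutes these three nonconstant maps through its surjection onto SL₂(𝔽₂) ≅ S₃. There are three cases.

*Case 1: Y is hyperelliptic*, with involution ι. Since g ≥ 3, every moving effective divisor of degree 3 contains a conjugate pair. So y_i = ιy_j identically for some i ≠ j, and hence for all i ≠ j. Then y₁ = ιy₂ = y₃ = ιy₁, which is impossible.

*Case 2: Y is not hyperelliptic and c is constant.* The divisors D(x) are fibres of one map ξ: Y → ℙ¹ of degree 3. So ξ∘y₁ = ξ∘y₂ = ξ∘y₃. This function is invariant under Γ₀(N) and under α⁻¹Γ₀(N)α, where α = diag(2,1). These groups generate a dense subgroup, so the function is constant. This is a contradiction.

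*Case 3: Y is not hyperelliptic and c is nonconstant.* A nonhyperelliptic curve of genus at least 4 has only finitely many pencils of degree 3. So g = 3. By Riemann–Roch, D(x) + u(π(x)) is canonical for a nonconstant morphism u: Y → Y. Thus u is an automorphism and t = −u_*.

We now use q-expansions, as in [BGGP, §7.1]. For the three newforms spanning the differentials of Y, the coefficients a₂ are real roots of unity. So a₂ = ±1 and a₄ = a₂² − 2 = −1. The associated differentials do not vanish at ∞, so q is a local parameter at P = π(∞). Every regular differential Σb_nq^{n−1}dq on Y therefore satisfies b₄ = −b₁.

Since T₂(∞) = 3∞, some differential has divisor 3P + u(P). For it b₁ = b₂ = b₃ = 0, so also b₄ = 0. Hence u(P) = P.

The three newform differentials are eigenvectors of u^* that do not vanish at this fixed point. Each has eigenvalue equal to the derivative of u at P, so their coefficients a₂ are equal. Then b₁ = 0 implies b₂ = 0, and no regular differential has a simple zero at P. This contradicts the fact that the canonical map is an embedding.

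**Conclusion.** Since h⁰(D(x)) = 1 for general x, the divisor D(x) depends only on π(x). This holds first for general x, and then for all x by continuity on X ×_Y X. As T₂ = T₂ᵗ, Proposition 3 shows that π is the projection to X_Δ for a lattice Δ ⊃ Γ₀(N).

The group Δ lies in PGL₂⁺(ℚ) and is bounded at every prime r. So it fixes a point of each Bruhat–Tits tree. The fixed set of Γ₀(N) is the standard vertex when r ≠ N, and the standard closed edge when r = N.

If Δ fixes an endpoint of that edge, it lies in PSL₂(ℤ) or in the w_N-conjugate of PSL₂(ℤ). Both groups have genus zero and contain Γ₀(N) as a maximal subgroup, so Δ = Γ₀(N). Otherwise Δ stabilizes the edge, so Δ ⊂ ⟨Γ₀(N), w_N⟩. In both cases the theorem follows. ∎

## References

- [Ab] D. Abramovich, *A linear lower bound on the gonality of modular curves*, IMRN (1996), 1005–1011.
- [APS] N. Adžaga, O. Pădurariu, F. Saia, *Unexpected isogenies and isomorphisms between quotients of modular and Shimura curves*, arXiv:2611.36132.
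- [BG] F. Bars, J. González, *The automorphism group of the modular curve X₀\*(N) with square-free level*, Trans. AMS 374 (2021).
- [BGGP] M. Baker, E. González-Jiménez, J. González, B. Poonen, *Finiteness results for modular curves of genus at least 2*, Amer. J. Math. 127 (2005); arXiv:math/0211394.
- [BH] M. Baker, Y. Hasegawa, *Automorphisms of X₀\*(p)*, J. Number Theory 100 (2003).
- [Bo] A. Borel, *Commensurability classes and volumes of hyperbolic 3-manifolds*, Ann. Scuola Norm. Sup. Pisa 8 (1981).
- [CU] L. Clozel, E. Ullmo, *Correspondances modulaires et mesures invariantes*, J. reine angew. Math. 558 (2003).
- [DLM1] V. Dose, G. Lido, P. Mercuri, *Automorphisms of Cartan modular curves of prime and composite level*, Algebra Number Theory 16 (2022).
- [DLM2] V. Dose, G. Lido, P. Mercuri, *Automorphisms of general modular curves*, arXiv:2610.08998.
- [DO] M. Derickx, P. Orlić, *Morphisms on the modular curve X₀(p) and degree 6 points*, arXiv:2506.21166.
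- [Ih] Y. Ihara, *Some remarks on the number of rational points of algebraic curves over finite fields*, J. Fac. Sci. Univ. Tokyo 28 (1981).
- [KM] M. Kenku, F. Momose, *Automorphism groups of the modular curves X₀(N)*, Compositio Math. 65 (1988).
- [KR] A. Kontogeorgis, V. Rotger, *On the non-existence of exceptional automorphisms on Shimura curves*, Bull. LMS 40 (2008).
- [LL] Q. Liu, D. Lorenzini, *Models of curves and finite covers*, Compositio Math. 118 (1999).
- [Mo] Y. Morita, *Reduction modulo 𝔓 of Shimura curves*, Hokkaido Math. J. 10 (1981).
- [MPSS] P. Mercuri, O. Pădurariu, F. Saia, C. Stirpe, *Point counts, automorphisms, and gonalities of Shimura curves*, arXiv:2507.15992.
- [Og] A. Ogg, *Über die Automorphismengruppe von X₀(N)*, Math. Ann. 228 (1977).
- [Oh] M. Ohta, *On ℓ-adic representations attached to automorphic forms*, Japan. J. Math. 8 (1982).
- [R1] K. Ribet, *Endomorphisms of semi-stable abelian varieties over number fields*, Ann. of Math. 101 (1975).
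- [R2] K. Ribet, *Galois representations attached to eigenforms with Nebentypus*, Lecture Notes in Math. 601 (1977).
- [Se] J.-P. Serre, *Abelian ℓ-adic Representations and Elliptic Curves*, Benjamin, 1968.
- [Sh1] G. Shimura, *Introduction to the Arithmetic Theory of Automorphic Functions*, Princeton, 1971.
- [Sh2] G. Shimura, *Construction of class fields and zeta functions of algebraic curves*, Ann. of Math. 85 (1967).
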